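# Geometric control of waves from a time-dependent region in nonsmooth domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the wave equation on an arbitrary bounded domain, for a $C^1$ metric, with Dirichlet or Neumann conditions. We prove that it is observable from every open space-time region that is met by all generalized rays. Rays are defined through the vector fields that preserve the domain. They obey the laws of Melrose and Sjöstrand wherever the boundary is $C^2$, and they may split at corners. This proves a conjecture of Le Rousseau, Lebeau, Terpolilli and Trélat.

In polygons we obtain a necessary and sufficient condition. Observability with a continuous weight holds if and only if the integral of the weight is bounded below along the billiard trajectories that avoid the vertices. Diffracted rays need not be observed, and no assumption is made on the angles or on the alignment of the vertices.

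**Keywords:** wave equation, geometric control condition, nonsmooth domain, polygonal billiard.

**AMS classification:** 35L05, 35A27, 93B07.

## 1. Introduction and main results

### 1.1. Framework

By the work of Rauch and Taylor [RT] and of Bardos, Lebeau and Rauch [BLR], waves in a smooth domain are observable from a cylinder $(0,T)\times\omega$ that is met by every generalized geodesic of Melrose and Sjöstrand [MS]. The condition is essentially necessary [BG]. Le Rousseau, Lebeau, Terpolilli and Trélat [LLTT] replaced the cylinder by any open subset of space-time. They require a smooth metric, a smooth boundary, and no contact of infinite order. After their main theorem, they note that even piecewise analytic boundaries are not covered. They conjecture that the result persists for nonsmooth boundaries if all the rays, which are no longer unique, meet the observation region.

For cylinders, the smoothness assumptions were lowered by Burq [B1], and then by Burq, Dehman and Le Rousseau [BDL1], who treat Dirichlet conditions for a $C^1$ metric and a $C^2$ boundary, without uniqueness of rays. At that regularity, Ben Said [BS] treats positive frequencies for the condition $\partial_nu+i\partial_tu=0$. For observation sets that are merely measurable, ray conditions do not suffice even in smooth domains [NX].

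At corners, Lebeau [L] in the analytic setting and Vasy [V] on smooth manifolds with corners proved that singularities follow broken rays that conserve tangential momentum. Control from a fixed region in domains with corners was studied by Burq [B2]. We have not compared the hypotheses of that paper with ours, and we claim no priority for what it gives on time-independent regions.

A cone point diffracts in all directions [CT], but under a nonfocusing assumption the diffracted wave is weaker than the geometric one [MW]. Baskin and Wunsch [BW] used this to prove resolvent estimates outside polygons. They assume that no three vertices are collinear, and that all *local* limits of regular trajectories escape. They leave open whether those that are not global limits can be discarded.

We prove two results. Theorem 1.4 establishes the conjecture of [LLTT] with no regularity of the boundary. Its proof tests the equation against translates of the solution by flows that preserve the domain, so that no boundary trace appears. Theorem 1.5 gives the exact condition in polygons: for observability, only global limits of regular trajectories matter.

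Several tools are borrowed.

- The reduction to high frequencies is a variant of a classical one (see [BDL2]), and invisible solutions are eliminated as in [LLTT].
- Transport equations for semiclassical measures at a boundary go back to [GL]. Their relation to Ambrosio's superposition principle is discussed in [BDL1].
- In polygons, we split sequences into a compact part and a part at infinity, as is done with two-microlocal measures (see [AM]). We also use an elementary version of Hörmander's global analytic wave front set [H2].

### 1.2. Setting

Let $M$ be a smooth $d$-dimensional manifold with a $C^1$ Riemannian metric $g$. Let $\Omega\subset M$ be a nonempty connected open set with compact closure. We set $V=H^1_0(\Omega)$ in the Dirichlet case and $V=H^1(\Omega)$ in the Neumann case. In the Neumann case we assume that $V$ embeds compactly in $L^2(\Omega)$, as it does when $\partial\Omega$ is locally the graph of a continuous function.

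Let $A$ be the selfadjoint operator of the form $q(u,v)=\int_\Omega g(\nabla u,\nabla\bar v)$ on $V$. Integrals in space are taken over $\Omega$ for the Riemannian volume. We consider
$$\partial_t^2u+Au=0, \tag{1.1}$$
with data in $V\times L^2(\Omega)$ orthogonal to $\ker A$. The energy $E(u)=\|\nabla u\|^2+\|\partial_tu\|^2$ is constant.

### 1.3. Observability

Let $T>0$ and let $Q$ be a relatively open subset of $(0,T)\times\overline\Omega$. Equation (1.1) is *observable from $Q$* if there is $C>0$ such that all solutions satisfy
$$E(u)\le C\iint_Q|\partial_tu|^2 . \tag{1.2}$$

#### 1.3.1. Rays in an arbitrary domain

Let $\mathfrak X$ be the set of compactly supported $C^1$ vector fields $X$ on $M$ whose flow $\Phi^X_s$ maps $\Omega$ onto itself for all $s$. It contains the fields that vanish on $\partial\Omega$ and is stable under multiplication by real $C^1$ functions. It is a vector space, by the Lie–Trotter formula applied to the closed invariant set $M\setminus\Omega$.

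A boundary point is *regular* if $\Omega=\{x_d>0\}$ in some $C^2$ chart around it. There, $n$ denotes the inward unit normal.

**Definition 1.1.** A *ray* is a Lipschitz curve $x:[0,T]\to\overline\Omega$ for which there is a measurable family $N(t)$ of nonnegative symmetric endomorphisms of $T_{x(t)}M$ with the following properties.

- **(R1)** Almost everywhere, $|\dot x|^2+\operatorname{tr}N=1$, and $NX=0$ for all $X\in\mathfrak X$.
- **(R2)** For all $X\in\mathfrak X$, in the sense of distributions,
$$\frac{d}{dt}g(\dot x,X)=g(\nabla_{\dot x}X,\dot x)+\operatorname{tr}(N\nabla X).$$
- **(R3)** For almost every $t$ such that $x(t)$ is a regular boundary point, $g(\nabla_{\dot x}n,\dot x)\le0$.

When $N=0$, the curve has unit speed, and (R2) says that its energy is stationary under deformations that preserve $\Omega$. Condition (R3) forbids creeping along a strictly concave wall. The term $N$ allows for oscillation across a very irregular boundary. The next proposition shows that it vanishes in the usual nonsmooth domains.

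We call $\mathcal E$ a *conical stratum* if, in some $C^2$ chart $(y,z)\in\mathbb R^k\times\mathbb R^{d-k}$, one has $\mathcal E=\{z=0\}$ and $\Omega$ coincides with $\mathbb R^k\times\mathcal C$ for an open cone $\mathcal C$.

**Proposition 1.2.** *Let $x$ be a ray.*

1. *In $\Omega$, it is a unit speed geodesic.*
2. *If $\mathcal E$ is a conical stratum, then $N(t)=0$ for almost every $t$ with $x(t)\in\mathcal E$. The momenta $g(\dot x,\partial_{y_j})$ are locally Lipschitz in the chart.*
3. *If $\Omega$ is a planar domain bounded by disjoint piecewise analytic simple curves, cusps being allowed, then $N=0$ almost everywhere and the visits to the vertices are isolated. Here the arcs are regular and analytic up to their endpoints.*
4. *Suppose that $x(t_0)$ is a regular boundary point. Either $t_0$ is an isolated transversal specular reflection, or $\dot x$ has a limit $\xi_0$ at $t_0$ that is tangent to $\partial\Omega$. In the second case, if $g(\nabla_{\xi_0}n,\xi_0)>0$ then $x$ is a geodesic near $t_0$. Otherwise $(x,\dot x)$ is differentiable at $t_0$, and its derivative is the geodesic field of $\partial\Omega$.*

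Items 1 and 4 are the laws that define the generalized geodesics of Melrose and Sjöstrand [H1, Definition 24.3.7]. Item 2 covers manifolds with corners, domains with conical points, all polyhedra, convex or not, and their images under $C^2$ diffeomorphisms. In these domains rays have unit speed and conserve the momentum tangent to each stratum that they hit, as in [L, V].

#### 1.3.2. The geometric control condition

**Definition 1.3.** The set $Q$ satisfies the *$t$-GCC* if for every ray $x$ there is $t\in(0,T)$ such that $(t,x(t))\in Q$.

### 1.4. Main results

**Theorem 1.4.** *In the setting of Section 1.2, if $Q$ satisfies the $t$-GCC, then (1.2) holds.*

By Proposition 1.2, this contains the main theorem of [LLTT] and removes its assumption on the order of contact.

A *polygon* is a bounded connected open subset of the Euclidean plane whose boundary is a finite union of disjoint simple closed polygonal curves. Let $\mathcal B_T$ be the set of unit speed billiard trajectories $x:[0,T]\to\overline\Omega$ that avoid the vertices.

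**Theorem 1.5.** *Let $\Omega$ be a polygon, with Dirichlet or Neumann conditions. Let $b\ge0$ be continuous on $[0,T]\times\overline\Omega$. There is $C>0$ such that*
$$E(u)\le C\int_0^T\!\!\int_\Omega b\,|\partial_tu|^2 \tag{1.3}$$
*for all solutions of (1.1) if and only if*
$$\inf_{x\in\mathcal B_T}\int_0^Tb(t,x(t))\,dt>0. \tag{1.4}$$

The proof applies to every compact connected oriented flat surface with cone points.

### 1.5. Consequences

For simplicity, assume that $\ker A=\{0\}$. By the duality argument used in [LLTT], the $t$-GCC implies that $\partial_t^2u+Au=\mathbf 1_Qf$ is exactly controllable in $V\times L^2(\Omega)$ in time $T$, with controls in $L^2$.

For a bounded time-independent damping, exponential decay is equivalent to observability of the undamped equation in some time [Ha]. Hence, in a polygon, a continuous damping $b(x)\ge0$ gives uniform exponential decay if and only if (1.4) holds for some $T$.

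## 2. Proofs

### 2.1. Reduction to high frequencies

A *packet* is a sequence $u_n(t)=e^{-it\sqrt A}f_n$, where $\|f_n\|=1$ and $f_n$ is spectrally supported in $\{|\sqrt A-h^{-1}|\le h^{-1/3}\}$, with $h=h_n\to0$. It is *invisible in $Q$* if $u_n\to0$ in $L^2$ on every compact subset of $Q$.

**Lemma 2.1.** *If no packet is invisible in $Q$, then (1.1) is observable from some open set $Q'\Subset Q$.*

*Proof.* By exhaustion of $Q$, there are $c>0$ and a smooth compactly supported $\theta$, whose support in $\mathbb R\times\overline\Omega$ lies in $Q$, such that
$$c\|f\|\le\|\theta e^{-it\sqrt A}f\|_{L^2(\mathbb R\times\Omega)}$$
whenever $\lambda$ is large and $f$ is spectrally supported in $\{|\sqrt A-\lambda|\le\lambda^{1/3}\}$. By conjugation, the same holds for $e^{it\sqrt A}$.

Write $v=\partial_tu=e^{-it\sqrt A}f^++e^{it\sqrt A}f^-$ and $f=(f^+,f^-)$, so that $E(u)=2\|f\|^2$. Take a real $\psi\in C_c^\infty(-1,1)$ with $\int\psi^2=1$. Set $\psi_\lambda=K^{-1/2}\psi((D_t-\lambda)/K)$. This is convolution with $e^{i\lambda s}K^{1/2}\check\psi(Ks)$, so Plancherel's theorem in $\lambda$ gives
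$$\int\|[\theta,\psi_\lambda]v\|^2d\lambda\le C\|f\|^2\int s^2K|\check\psi(Ks)|^2ds\le CK^{-2}\|f\|^2 .$$
Apply the first inequality to $\psi_\lambda v$ for large $|\lambda|$, square it, and integrate in $\lambda$. Fixing $K$ large, we obtain, for some $\Lambda$,
$$\|f\|^2\le C\|\theta v\|^2+C\|\mathbf 1_{A\le\Lambda}f\|^2. \tag{2.1}$$

Choose $Q'\Subset Q$ containing the support of $\theta$ in $\mathbb R\times\overline\Omega$. Let $\mathcal N$ be the space of those $v$ that vanish in $Q'$. It is finite dimensional by (2.1). For $v\in\mathcal N$, inequality (2.1) bounds the difference quotients of $v$ in time, so $\partial_tv\in\mathcal N$.

If $\mathcal N\ne\{0\}$, it therefore contains some $e^{i\tau t}w\neq0$ with $Aw=\tau^2w$. The function $w$ vanishes on an open subset of $\Omega$. This contradicts unique continuation for elliptic operators with Lipschitz coefficients [AKS]. Thus $\mathcal N=\{0\}$.

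Finally, a sequence with $\|f\|=1$ and $v\to0$ in $L^2(Q')$ would converge weakly to $0$. This contradicts (2.1), since $\mathbf 1_{A\le\Lambda}$ has finite rank. ∎

From now on we drop the index $n$, and we take limits along a fixed free ultrafilter. Set
$$\mathcal L=\partial_t+\tfrac i2(h^{-1}+hA).$$
A packet satisfies, in $L^2(\Omega)$ and uniformly in time,
$$(h^2A-1)u=O(h^{2/3}),\qquad \mathcal Lu=\tfrac{ih}2(\sqrt A-h^{-1})^2u=O(h^{1/3}). \tag{2.2}$$

For a Hilbert space $H$, let $\widehat H$ be the Hilbert space of bounded sequences in $H$ modulo those that tend to $0$. Bounded sequences of operators act on it. Recall that a $*$-representation of $C_0(Z)$ extends to bounded Borel functions, and that an operator intertwining two representations also intertwines their extensions.

### 2.2. Proof of Proposition 1.2

Fields supported in $\Omega$ belong to $\mathfrak X$. Hence $N=0$ in $\Omega$, and (R2) is the geodesic equation. This proves item 1.

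Suppose that $X\in\mathfrak X$ vanishes on a submanifold $\mathcal E$. At almost every time at which $x(t)\in\mathcal E$, the Lipschitz function $g(\dot x,X)$ has derivative zero and $\dot x$ is tangent to $\mathcal E$. Then (R2) gives
$$\operatorname{tr}(N\nabla X)=0. \tag{2.3}$$
For a conical stratum, the fields $\partial_{y_j}$ and $X=z\cdot\partial_z$ belong to $\mathfrak X$ after a cutoff. On $\mathcal E$, the range of $I-\nabla X$ is $T\mathcal E$, which $N$ annihilates. So (2.3) reads $\operatorname{tr}N=0$, and item 2 follows.

For item 3, it suffices to find $X\in\mathfrak X$ that vanishes at a given vertex and whose differential there is positive definite. Then $g(\dot x,X)$ is strictly increasing while the ray is near the vertex. Use linear coordinates that are orthonormal at the vertex.

- If the two half-tangents differ, the boundary is a graph $x_2=F(x_1)$ with $F(0)=0$. Take $X=x_1\partial_1+(x_2+x_1F'-F)\partial_2$. This field is $C^1$, and $dX(0)=I$.
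- At a cusp, the arcs are graphs of $F$ and $F+G$ over $x_1\ge0$, with $F'(0)=0$ and $G$ vanishing to a finite order $k$. Take $X=x_1\partial_1+\big(x_1F'+(x_2-F)x_1G'/G\big)\partial_2$. Then $dX(0)=\operatorname{diag}(1,k)$.

For item 4, let $\rho=x_d$ and $n=\nabla\rho/|\nabla\rho|$. Complete $n$ locally to an orthonormal frame by fields $e_1,\dots,e_{d-1}\in\mathfrak X$, and put $\nu=g(\dot x,n)$. By item 2, $N=0$, so $\nu^2=1-\sum g(\dot x,e_j)^2$ is Lipschitz. We have $\dot\rho=|\nabla\rho|\nu$. Off the boundary, $\dot\nu=\kappa:=g(\nabla_{\dot x}n,\dot x)$. On the contact set, $\nu=0$ almost everywhere. Hence $(\nu^2)'=2\kappa\nu$ almost everywhere.

Suppose that $\nu^2(t_0)>0$. Near $t_0$ the contact set is null, and $\rho$ is strictly monotone on each complementary interval. Thus $t_0$ is an isolated contact, at which only the sign of $\nu$ changes.

Suppose that $\nu^2(t_0)=0$. Then $\dot x\to\xi_0$ and $\kappa\to\kappa_0=g(\nabla_{\xi_0}n,\xi_0)$ as $t\to t_0$.

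If $\kappa_0>0$, then $\nu$ increases off the boundary, so a ray that leaves the boundary near $t_0$ does not return near $t_0$. The contact set is locally an interval, and by (R3) it is a point.

If $\kappa_0\le0$, the function $m=\nu^2/2-\kappa_0\rho/|\nabla\rho(x(t_0))|$ satisfies $m(t_0)=0$ and $|\dot m|\le o(1)\sqrt m$. Hence $\nu=o(|t-t_0|)$. Together with (R2) for the $e_j$, this gives the stated derivative. ∎

Items 1 and 2 did not use (R3).

### 2.3. Proof of Theorem 1.4

We shall prove the following statement.

**Proposition 2.2.** *For every packet $u$ there is a probability measure $\mathbb P$ on curves, carried by rays, such that for all continuous $\phi$,*
$$\lim\int_0^T\!\!\int_\Omega\phi|u|^2=\int\!\!\int_0^T\phi(t,x(t))\,dt\,d\mathbb P(x).$$

Under the $t$-GCC every ray spends a positive time in the open set $Q$. So no packet is invisible in $Q$, and Theorem 1.4 follows from Lemma 2.1.

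In this section, norms, inner products and $q$ include integration over $(0,T)$. Let $\mathsf DX$ be the symmetric bilinear form associated with $\nabla X$. Since $X$ and $g$ are $C^1$, we have $(\Phi^X_s)^*g=g+2s\,\mathsf DX+o(s)$ uniformly. For $X\in\mathfrak X$, a change of variables gives
$$\langle v,w\circ\Phi^X_{-s}\rangle=\langle(1+s\operatorname{div}X)\,v\circ\Phi^X_s,w\rangle+o(s)\|v\|\|w\|, \tag{2.4}$$
$$q(v,w\circ\Phi^X_{-s})=\int\big[(1+s\operatorname{div}X)g-2s\,\mathsf DX\big]\big(\nabla(v\circ\Phi^X_s),\nabla\bar w\big)+o(s)\|\nabla v\|\|\nabla w\|. \tag{2.5}$$

#### Step 1. A commutative algebra

Equip $L^2(0,T;V)$ with the norm $\|v\|+\|h\nabla v\|$. A bounded sequence $v$ is *on shell* if $(h^2A-1)v\to0$ in the dual norm. Packets are on shell. For $v,w$ on shell,
$$\lim\int\phi\,g(h\nabla v,h\nabla\bar w)=\lim\int\phi\,v\bar w, \tag{2.6}$$
first for $\phi\in C^1$ and then for continuous $\phi$.

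Let $\mathcal H$ be the closure in $\widehat{L^2}$ of the classes of such sequences. By (2.6), $P_Y=-ihY$ defines a bounded map $\mathcal H\to\widehat{L^2}$ for every continuous vector field $Y$.

For $X\in\mathfrak X$, set $W_Xv=v\circ\Phi^X_h$. By (2.4), (2.5) and the Leibniz rule, $W_X$ and multiplication by $\phi\in C^1$ preserve on-shell sequences. They commute on $\mathcal H$, and $W_X$ is unitary there.

We have $W_XW_Y=W_{X+Y}$ on $\mathcal H$. Indeed, the diffeomorphisms $\Psi_s=\Phi^Y_s\circ\Phi_s^X\circ\Phi^{X+Y}_{-s}$ preserve $\Omega$ and have velocity $O(s)$. Thus $\|v\circ\Psi_h-v\|\le Ch^2\|\nabla v\|\to0$.

Next,
$$s^{-1}(W_{sX}v-v)-hXv=s^{-1}\int_0^shX(W_{\sigma X}v-v)\,d\sigma .$$
Uniformly for $0\le\sigma\le1$, we have
$$\|h\nabla(W_{\sigma X}v-v)\|\le\|W_{\sigma X}v-v\|+o(1)\le C\sigma\|v\|+o(1).$$
It follows that $P_X$ is a bounded selfadjoint operator on $\mathcal H$ and that $W_X=e^{iP_X}$.

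The multiplications and the $W_X$ therefore generate a commutative $C^*$-algebra $\{\operatorname{Op}(a):a\in C(Z)\}$, with $Z$ compact. Write $P_X=\operatorname{Op}(p_X)$. Choose a sequence $(X_j)$ dense in $\mathfrak X$ for the seminorm $\sup_{\overline\Omega}(|X|+|\nabla X|)$. The functions $t,x,p_{X_j}$ embed $Z$ in $[0,T]\times\overline\Omega\times\mathbb R^{\mathbb N}$. Define a measure $\mu$ on $Z$ by
$$\int a\,d\mu=\langle\operatorname{Op}(a)u,u\rangle .$$
Its time marginal is Lebesgue measure.

#### Step 2. Moments

Let $Y$ be a continuous real vector field and $K$ a continuous real symmetric bilinear form. Consider the bounded forms $\langle P_Yv,w\rangle$ and $\lim\int K(h\nabla v,h\nabla\bar w)$ on $\mathcal H$. Each takes the same value at $(Bv,w)$ and at $(v,B^*w)$. For $B=\phi$ this follows from the Leibniz rule. For $B=W_X$ it follows from a change of variables and uniform continuity. So it holds for all $B$ in the algebra.

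On $v=\operatorname{Op}(a)u$ and $w=\operatorname{Op}(c)u$, these forms are thus given by bounded densities. They are linear over continuous functions in $Y$ and $K$, so they read
$$\int a\bar c\,g(\tilde\xi,Y)\,d\mu\qquad\text{and}\qquad\int a\bar c\,\operatorname{tr}(K\sigma)\,d\mu .$$
Here $\tilde\xi$ is a complex vector and $\sigma$ a real symmetric tensor, both bounded Borel functions on $Z$. Put $\xi=\operatorname{Re}\tilde\xi$ and $N=\sigma-\xi\otimes\xi$. For bounded Borel $a$ and real $c$, expanding the square gives
$$\|P_Y\operatorname{Op}(a)u-\operatorname{Op}(ca)u\|^2=\int\big[g(NY,Y)+(g(\xi,Y)-c)^2\big]|a|^2d\mu . \tag{2.7}$$
We use this first with $c=g(\xi,Y)$, and then with $Y=X\in\mathfrak X$ and $c=p_X$. Together with (2.6), this gives, $\mu$-almost everywhere,
$$N\ge0,\qquad NX=0,\qquad p_X=g(\xi,X),\qquad|\xi|^2+\operatorname{tr}N=1. \tag{2.8}$$

#### Step 3. Transport

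For $a=F(t,x,p_{Y_1},\dots,p_{Y_m})$, with $Y_j\in\mathfrak X$ and $F\in C^1$ compactly supported in $0<t<T$, set
$$Ha=\partial_tF+d_xF(\xi)+\sum_j\partial_{p_j}F\,\operatorname{tr}(\sigma\nabla Y_j).$$

**Lemma 2.3.** *Let $B$ be a finite sum of operators $\phi W_X$, with $\phi\in C_c^1((0,T)\times M)$ and $X\in\mathfrak X$. Let $a$ be the corresponding sum of the functions $\phi e^{ip_X}$. If $w$ is on shell and has class $\operatorname{Op}(c)u$, then*
$$\lim\langle\mathcal L(Bu),w\rangle=\int\bar c\,Ha\,d\mu .$$

*Proof.* We may assume that $B=\phi W_X$ with $\phi$ real. Put $v=W_Xu$. By (2.2),
$$\langle\mathcal L(Bu),w\rangle=\langle\partial_t\phi\,v,w\rangle+\tfrac{ih}2\big(q(\phi v,w)-\langle W_XAu,\phi w\rangle\big)+o(1).$$
Expand the two sides of $\langle Au,W_{-X}(\phi w)\rangle=q(u,W_{-X}(\phi w))$ by (2.4) and (2.5). The terms containing $\operatorname{div}X$ cancel up to $o(1/h)$, by (2.2) and (2.6). Hence
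$$h\langle W_XAu,\phi w\rangle=hq(v,\phi w)-2\int\phi\,\mathsf DX(h\nabla v,h\nabla\bar w)+o(1).$$
Moreover,
$$\tfrac{ih}2\big(q(\phi v,w)-q(v,\phi w)\big)=\tfrac12\langle P_{\nabla\phi}v,w\rangle+\tfrac12\langle v,P_{\nabla\phi}w\rangle .$$
By Step 2, the limit is
$$\int\bar c\,e^{ip_X}\big(\partial_t\phi+d\phi(\xi)+i\phi\operatorname{tr}(\sigma\nabla X)\big)d\mu .\qquad ∎$$

Take $w=u$. Since $\langle\mathcal L(Bu),u\rangle=-\langle Bu,\mathcal Lu\rangle\to0$, we get $\int Ha\,d\mu=0$. Approximation in $C^1$ by Fourier series in the variables $p$ extends this to all $F$.

We now use the superposition principle [AT, Theorem 7.1]. It states the following. Let $(\mu_t)$ be a weakly continuous curve of probability measures on $\mathbb R^{\mathbb N}$ that solves the continuity equation, tested on cylindrical functions, for a Borel field with integrable components. Then the $\mu_t$ are the time marginals of a probability measure carried by integral curves of that field.

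Embed $M$ in a Euclidean space and disintegrate $\mu=\mu_t\,dt$. The equation $\int Ha\,d\mu=0$ is a continuity equation with bounded components, so $\mu_t$ has a weakly continuous version. We obtain a measure $\mathbb P$ carried by curves in $Z$ along which
$$\dot x=\xi,\qquad\dot p_{X_j}=\operatorname{tr}(\sigma\nabla X_j).$$
By (2.8), Fubini's theorem and the density of the $X_j$, almost all of these curves satisfy (R1) and (R2).

#### Step 4. Diffractive points

It remains to prove (R3). We work near a regular boundary point, with $\rho,n,e_j$ as in Section 2.2. We extend $\rho$ to a $C^2$ function that is nonnegative on $\overline\Omega$.

By Step 3 and items 1 and 2 of Proposition 1.2, we have $N=0$ and $|\xi|=1$ almost everywhere above the chart, and $\xi$ is tangent to the boundary where $\rho=0$. By (2.7), for $Y$ supported in the chart,
$$P_Y\operatorname{Op}(a)u=\operatorname{Op}\big(g(\xi,Y)a\big)u. \tag{2.9}$$
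Let $p=(p_{e_1},\dots,p_{e_{d-1}})$ and $r=1-|p|^2=g(\xi,n)^2$. As the frame is orthonormal,
$$Hr=2g(\xi,n)\,g(\nabla_\xi n,\xi)=O(\sqrt r). \tag{2.10}$$

Fix a point $(t,x,p)$ with $0<t<T$, $\rho=r=0$ and $g(\nabla_\xi n,\xi)>0$, where $\xi=\sum p_je_j$. We must show that $\{\rho=r=0\}$ is $\mu$-null near this point.

Let $0\le\beta\le1$ be a cutoff in the chart, equal to $1$ near $x$, and let $Y=\beta\nabla\rho$. There are $\kappa>0$ and a neighborhood $U$ of the point, in the variables $(t,x,p)$, on which $\beta=1$ and $\mathsf DY(\xi,\xi)\ge\kappa$ almost everywhere. We claim that
$$\int|a|^2d\mu\le C\int_{Z\setminus U}|a|^2d\mu+C\Big|\int g(\xi,Y)\,\bar a\,Ha\,d\mu\Big| \tag{2.11}$$
for all $a$ as in Lemma 2.3 whose coefficients $\phi$ are supported in $\{\beta=1\}$, with $C$ independent of $a$.

Assume this claim. By density, (2.11) holds for $a=a_0(t,x,p)\theta(r/\delta)$, where $a_0\in C^1_c(U)$ and $\theta\in C_c^\infty(-1,1)$ equals $1$ near $0$. By (2.10), the right side is at most $C\sqrt\delta+C\mu(U\cap\{0<r<\delta\})$, which tends to $0$ with $\delta$. Hence $\int_{r=0}|a_0|^2d\mu=0$, and (R3) follows.

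*Proof of (2.11).* Let $\mathsf S=\mathbf 1_{|h^2A-1|\le h^{1/2}}$ and $v=\mathsf SBu$. Since $(h^2A-1)Bu=O(h^{2/3})$ in the dual norm, $v$ has the same class $\operatorname{Op}(a)u$ as $Bu$. By density, $\mathsf S$ fixes every class $\operatorname{Op}(c)u$.

For a constant $L\ge1$ to be chosen, set
$$\varepsilon=Lh^{2/3},\qquad s=\rho/\varepsilon,\qquad\chi=1-e^{-s},\qquad X=\chi Y .$$
The field $X$ vanishes on $\partial\Omega$, so $X\in\mathfrak X$. The operator $K=-ih(X+\frac12\operatorname{div}X)$ is symmetric on $V$ by (2.4).

As $h/\varepsilon\to0$, multiplication by $\chi$ preserves $\mathcal H$ and commutes with the algebra. It fixes $\operatorname{Op}(c)u$ when $c=0$ almost everywhere on $\{\rho=0\}$. By (2.9), the class of $Kv$ is therefore $\operatorname{Op}(g(\xi,Y)a)u$. Lemma 2.3, with $w=\mathsf SKv$, gives
$$\lim\langle\mathcal Lv,Kv\rangle=\int g(\xi,Y)\,\bar a\,Ha\,d\mu . \tag{2.12}$$

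For fixed $h$, since $v(t)\in D(A)$, formula (2.5) gives Rellich's identity
$$\operatorname{Re}\langle Av,Xv\rangle=\int\Big(\mathsf DX(\nabla v,\nabla\bar v)-\tfrac12\operatorname{div}X\,|\nabla v|^2\Big).$$
Also $\operatorname{Re}\langle\partial_tv,Kv\rangle=0$, because $v$ is compactly supported in time. Consequently,
$$-2\operatorname{Re}\langle\mathcal Lv,Kv\rangle=\int\mathsf DX(h\nabla v,h\nabla\bar v)+\tfrac12R(\operatorname{div}X),$$
where
$$R(m)=\operatorname{Re}\langle(h^2A-1)v,mv\rangle-\int m\big(|h\nabla v|^2-|v|^2\big).$$

Put $v_\rho=h\,g(\nabla\rho,\nabla v)$ and
$$I_0=\int\chi|v|^2,\qquad I_1=\varepsilon^{-1}\int\beta e^{-s}|v_\rho|^2,\qquad I_2=\int\beta e^{-s}|v|^2 .$$
Until $L$ is fixed, constants are independent of $L$. We have $\mathsf DX=\chi\,\mathsf DY+\varepsilon^{-1}\beta e^{-s}d\rho\otimes d\rho$. By (2.9),
$$\int\mathsf DX(h\nabla v,h\nabla\bar v)\ge\kappa I_0+I_1-C\int_{Z\setminus U}|a|^2d\mu-o(1).$$

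Next, $\operatorname{div}X=\chi\operatorname{div}Y+m$, with $m=\varepsilon^{-1}\beta e^{-s}|\nabla\rho|^2$. By (2.9) and the choice of $\mathsf S$, we have $R(\chi\operatorname{div}Y)=o(1)$. Since $m$ is $C^1$,
$$|R(m)|=h^2\Big|\operatorname{Re}\int\bar v\,g(\nabla m,\nabla v)\Big|\le\frac{Ch}{\varepsilon^2}\int\beta e^{-s}|v||v_\rho|+o(1)\le I_1+CL^{-3}I_2+o(1).$$

To bound $I_2$, use $\int\operatorname{div}(\varepsilon se^{-s}|v|^2Y)=0$, that is,
$$\int(1-s)e^{-s}\beta|\nabla\rho|^2|v|^2+\frac{2\varepsilon}h\operatorname{Re}\int se^{-s}\beta\,\bar v\,v_\rho=o(1).$$
We have $se^{-s}\le\chi$, $s^2e^{-s}\le2\chi$ and $\varepsilon^3/h^2=L^3$. Young's inequality then gives
$$I_2\le CLI_0+CL^2I_1+o(1). \tag{2.13}$$
Fixing $L$ large, we find
$$-2\operatorname{Re}\langle\mathcal Lv,Kv\rangle\ge\tfrac\kappa2I_0+\tfrac14I_1-C\int_{Z\setminus U}|a|^2d\mu-o(1).$$
Finally, $\|v\|^2=I_0+I_2+o(1)$. With (2.12) and (2.13), this proves (2.11). Proposition 2.2 and Theorem 1.4 are proven. ∎

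### 2.4. Proof of Theorem 1.5

Glue two copies of $\Omega$ along the boundary. This gives a compact oriented flat surface $S$, on which a vertex of angle $\alpha$ becomes a cone point of angle $2\alpha$. Let $S^\circ$ be the complement of the vertices. Dirichlet and Neumann waves lift to odd and even waves for the Friedrichs Laplacian of $S$. We lift $b$ as an even function.

A *limit ray* is a uniform limit on $[0,T]$ of unit speed geodesics of $S^\circ$. Limit rays form a compact set. Condition (1.4) says that each of them meets $Q=\{0<t<T,\ b>0\}$.

The necessity of (1.4) is classical. By Egorov's theorem, the half-wave issued from a coherent state concentrates on any prescribed geodesic $x:[0,T]\to S^\circ$. We may assume that $x(0)$ is not above $\partial\Omega$. Applying (1.3) to the odd or even part of this wave gives a uniform lower bound for $\int_0^T b(t,x(t))\,dt$.

Now assume (1.4). By Lemma 2.1, it suffices to derive a contradiction from a packet $u$ on $S$ that is invisible in $Q$.

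#### Step 1. Amplitudes along geodesics

Choose $\delta>0$ such that the discs of radius $6\delta$ about the vertices are disjoint exact cones. By compactness, choose $0<\varepsilon<\delta/2$ such that every limit ray meets the open set
$$Q_\varepsilon=\{(t,x):[t-\varepsilon,t+\varepsilon]\times\{x\}\subset Q\}.$$
Fix a smooth function $\chi$ that is positive on $(-\varepsilon,\varepsilon)$ and zero elsewhere.

Let $U(t)=e^{-it(h^{-1}+hA)/2}$ be the propagator of $\mathcal L$ on a cone, and let $U_0(t)$ be the propagator on the plane.

In this section, $\operatorname{Op}$ is the usual semiclassical quantization [Z]. It represents $C_0(T^*S^\circ)$ on $\widehat{L^2(S)}$, and we extend it to bounded Borel symbols. The measure $\mu_t$ of $u(t)$ is carried by $\{|\xi|=1\}$, and $u(t)-\operatorname{Op}(1)u(t)$ is concentrated at the vertices.

By (2.2), Egorov's theorem takes the following form. If $a_t=a(x-t\xi,\xi)$ stays compactly supported over a flat chart, then $\operatorname{Op}(a_t)u(t)$ evolves under $U_0$. This extends from smooth to Borel symbols. The functions $t\mapsto\|\theta u(t)\|^2$ are equicontinuous for smooth $\theta$, so $\mu_t$ vanishes above the section of $Q$ at every time $t$.

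An *edge* is a maximal unit speed geodesic $e:(t_e^-,t_e^+)\to S^\circ$, together with its time parametrization. It is *seen* if it meets $Q_\varepsilon$. By the above, for a seen edge,
$$(e(t+s),\dot e(t+s))\notin\operatorname{supp}\mu_t\qquad\text{if }|s|\le\varepsilon\text{ and }t_e^-<t+s<t_e^+. \tag{2.14}$$

Let $\iota_e$ be the oriented local isometry from a neighborhood of $(t_e^-,t_e^+)\times\{0\}\subset\mathbb R^2$ into $S^\circ$ with $\iota_e(t,0)=e(t)$. The *amplitude* of $e$ is
$$\psi_e=U_0(-t)\operatorname{Op}\big(\chi(x_1-t)\mathbf 1_{\{x_2=0,\ \xi=(1,0)\}}\big)(u(t)\circ\iota_e)\in\widehat{L^2(\mathbb R^2)}.$$
It does not depend on $t\in(t_e^-+\varepsilon,t_e^+-\varepsilon)$. It vanishes if $e$ is seen.

Near a vertex we use oriented polar coordinates $(r,y)$, with $y\in Y=\mathbb R/2\alpha\mathbb Z$. If $e$ arrives at the vertex along $y=y_0$, its *successors* $e^\pm$ are the edges that leave at the same time along $y=y_0\pm\pi$. Predecessors are defined by inverting these two maps.

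A *chain* is a sequence of successive edges that covers the time interval $(0,T)$, with a sign at each junction. **A chain whose signs change at most once is a limit ray.** Indeed, take a line $x_2=a_0+a_1x_1$ that passes below the junctions of sign $+$ and above those of sign $-$. For small $a_0,a_1$, it defines a geodesic of $S^\circ$ close to the chain.

We shall use the following dichotomy. Let $H=L^2(\Sigma;\mathcal K)$, where $\Sigma$ is a circle or a line and $\mathcal K$ is a Hilbert space. Operators on $L^2(\Sigma)$ act on $\widehat H$. Let $\widehat H_\infty$ be the common kernel of the compact ones. This subspace reduces every operator on $L^2(\Sigma)$. It contains every vector concentrated at one point of $\Sigma$.

**(D)** *If $v\notin\widehat H_\infty$, there is a bounded linear map $\Lambda:\widehat H\to L^2(\Sigma)$ that commutes with all bounded operators on $L^2(\Sigma)$ and satisfies $\Lambda v\ne0$.*

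Indeed, for some $\phi\in L^2(\Sigma)$, the vectors $k=\int_\Sigma v\bar\phi\in\mathcal K$ do not tend to $0$. Let $\Lambda w$ be the weak limit of $\langle w,k\rangle_{\mathcal K}$.

#### Step 2. Scattering at a vertex

Fix a vertex and a time $t_0$. Let $\mathcal K=L^2(\mathbb R_+,\lambda\,d\lambda)$. In flat charts with origin at the vertex, define
$$u^\pm=\operatorname{Op}\big(\chi(x\cdot\xi\mp\delta)\mathbf 1_{\{x\wedge\xi=0,\ |\xi|=1\}}\big)u(t_0\pm\delta).$$
These are the radially outgoing and incoming parts of the wave.

**Lemma 2.4.** *There are $f^\pm\in\widehat{L^2(Y;\mathcal K)}$ with*
$$f^+=e^{-i\pi|D_y|}f^- \tag{2.15}$$
*and with the following properties.*

1. *For every Borel subset $B$ of a short arc of $Y$, the vector $\mathbf 1_Bf^\pm$ is the Euclidean Fourier transform of $U_0(\mp\delta)\mathbf 1_Bu^\pm$, evaluated at $\pm\lambda(\cos y,\sin y)$.*
2. *If $f^-=0$, then $u(t_0)$ has no mass at the vertex.*

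*Proof.* Let $\beta$ be a radial cutoff equal to $1$ for $r\le4\delta$ and supported in $r<5\delta$. On the infinite cone, set $w(t)=U(t-t_0)\beta u(t_0)$. As classes, $w(t)=u(t)$ in $r<2\delta$ for $|t-t_0|\le\delta$. This is finite speed of propagation: $\beta u-w$ is on shell and solves $\mathcal L(\beta u-w)=o(1)$ in $r<4\delta$, so its mass weighted by a decreasing cutoff of $r+|t-t_0|$ stays $o(1)$.

Consider the commuting selfadjoint operators $\mathbf s=-ih(r\partial_r+1)$ and $\mathbf j=hD_y$. Away from the tip, their functional calculus is that of the symbols $x\cdot\xi$ and $x\wedge\xi$. On the part of $w(t)$ concentrated at the tip, both vanish, since their coefficients are $O(r)$ and $h\nabla w$ is bounded.

We have $U(-t)\mathbf sU(t)=\mathbf s+th^2A$, and $h^2A$ acts as $1$ on $w$. Therefore
$$w'(t)=\chi(\mathbf s-t+t_0)\mathbf 1_{\{0\}}(\mathbf j)w(t)$$
evolves under $U$, and $w'(t_0\pm\delta)=u^\pm$. Since $\chi(0)>0$, mass of $u(t_0)$ at the tip forces $w'(t_0)\ne0$.

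Define unitary maps $\mathcal F_\pm$ by
$$\mathcal F_\pm\big(v(r)e^{i\nu y}\big)=e^{\mp i\pi|\nu|/2}e^{i\nu y}\int_0^\infty J_{|\nu|}(\lambda r)v(r)\,r\,dr .$$
They conjugate $A$ to $\lambda^2$ [CT]. Set $f^\pm=\mathcal F_\pm w'(t_0)$. Then (2.15) and item 2 hold.

For the cone of angle $2\pi$, the map $\mathcal F_+$ is the Fourier transform. For item 1, we show that $\mathcal F_+$ agrees with the Euclidean transform on $v=\mathbf 1_Bu^+$. On any cone, the plane included, the formula for the Schrödinger kernel [F] reads
$$e^{-i\tau A}\big(e^{-ir^2/4\tau}v\big)(r,y)=\frac{e^{ir^2/4\tau}}{2i\tau}(\mathcal F_+v)\Big(\frac r{2\tau},y\Big).$$
Take $\tau=2h\delta$. The vector $e^{-ir^2/4\tau}v$ is microlocalized on radial covectors of size $1-r/4\delta>0$. They move away from the tip inside a flat sector. By Egorov's theorem, the left side is the same on the cone and on the plane, and hence so is $\mathcal F_+v$.

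In particular, $\mathcal F_+$ commutes with functions of $y$ on such outgoing vectors. This proves item 1 for $f^+$. For $f^-$, use $\mathcal F_-v=\overline{\mathcal F_+\bar v}$. ∎

Let $\Pi^+=\mathbf 1_{D_y>0}$, $\Pi^-=1-\Pi^+$ and $\tau_af(y)=f(y-a)$. Then (2.15) reads
$$f^+=\tau_\pi\Pi^+f^-+\tau_{-\pi}\Pi^-f^-. \tag{2.16}$$
The projections $\Pi^\pm$ commute with continuous functions modulo compact operators. On $\widehat H_\infty$ they therefore commute with Borel functions of $y$. The range of $\mathbf 1_{\{y_0\}}$ lies in $\widehat H_\infty$, so
$$\Pi^\pm\mathbf 1_{\{y_0\pm\pi\}}f^+=\tau_{\pm\pi}\Pi^\pm\mathbf 1_{\{y_0\}}f^-. \tag{2.17}$$

We rewrite (2.17) in terms of amplitudes. Let $e$ arrive along $y_0$ at time $t_0$. In the chart $\iota_e$, the vertex is the point $(t_0,0)$. By Lemma 2.4, with angles measured from $y_0$, the vector $\mathbf 1_{\{y_0\}}f^-$ equals $e^{i\lambda t_0\cos y}\hat\psi_e(\lambda,y)$ times a unimodular function of $\lambda$. Here $\hat\psi_e$ is the Fourier transform in polar coordinates. The same formula, with the same function of $\lambda$, relates $\mathbf 1_{\{y_0\pm\pi\}}f^+$ to $\psi_{e^\pm}$.

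All these vectors are concentrated at $y=0$. Make the unitary change of variable $\eta=2\sqrt\lambda\sin(y/2)$, for which $\lambda\cos y=\lambda-\eta^2/2$. On such vectors it turns $\Pi^\pm$ into $\mathbf 1_{\pm D_\eta>0}$. Indeed, the passage from the circle to the line through $2\sin(y/2)$ changes these projections locally by compact operators, and dilations commute with them.

From now on we regard $\psi_e$ as an element of $\widehat{L^2(\mathbb R_\eta;\mathcal K)}$. Then (2.17) becomes
$$\Pi^\pm_t\psi_{e^\pm}=\Pi^\pm_t\psi_e\quad\text{at }t=t_e^+,\qquad\text{where }\ \Pi_t^\pm=\mathbf 1_{\pm(D_\eta-t\eta)>0}. \tag{2.18}$$

#### Step 3. Aligned vertices

Only edges whose time interval meets $(0,T)$ are considered in this step. An edge is *active* if $\psi_e\neq0$.

**Lemma 2.5.** *Let $(\psi_e)$ be any family that satisfies (2.18) at the junction times in $(0,T)$. If some edge $e_0$ is active, there is a chain of active edges whose signs change at most once.*

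*Proof.* By (2.18), at a junction an active edge has an active successor, and likewise an active predecessor. The lengths of edges are bounded below. Hence every active edge lies on a chain of active edges, and finitely many chains pass through a given edge.

For a sign $\sigma$, say that $e$ is *$\sigma$-free forward* if $e$ and all its iterated $\sigma$-successors are active. Say that it is *free forward* if this holds for some $\sigma$. Define *free backward* similarly. An edge that is free in both directions lies on a chain of the required kind.

For $z=(z_1,z_2)\in\mathbb R^2$, let
$$\phi_z(\eta)=\pi^{-1/4}e^{iz_1\eta-(\eta-z_2)^2/2},\qquad\ell_t(z)=z_1-tz_2 .$$
In the state $\phi_z$, the operator $D_\eta-t\eta$ has a Gaussian law with mean $\ell_t(z)$ and variance $(1+t^2)/2$. Thus
$$\|\Pi_t^\mp\phi_z\|\le e^{-c\,\ell_t(z)^2}\qquad\text{if }\pm\ell_t(z)>0. \tag{2.19}$$

We may apply to the whole family any linear map that commutes with the $\Pi_t^\pm$ and does not annihilate $\psi_{e_0}$. This preserves (2.18) and creates no active edge. By (D), two cases remain.

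*Case 1: all $\psi_e$ belong to $L^2(\mathbb R)$.* Let $\Sigma(\psi)$ be the set of unit vectors $z$ for which there is no $c>0$ with $\langle\psi,\phi_{Rz}\rangle=O(e^{-cR^2})$ as $R\to+\infty$. We need two facts.

- **(a)** If $\Pi_t^\sigma\psi=\Pi_t^\sigma\psi'$, then $\Sigma(\psi)$ and $\Sigma(\psi')$ coincide on $\{\sigma\ell_t>0\}$.
- **(b)** If $\psi\ne0$ and $\Pi_t^\sigma\psi=0$, then $\Sigma(\psi)$ contains both unit vectors of the line $\{\ell_t=0\}$.

Fact (a) follows from (2.19). For (b), a rotation of phase space, given by the harmonic oscillator, turns $D_\eta-t\eta$ into a multiple of the position operator. It maps coherent states to coherent states. Along the line $\{\ell_t=0\}$, the function $|\langle\psi,\phi_z\rangle|$ is then the modulus of the Fourier transform $G$ of a nonzero $L^2$ function supported in a half-line. By the Paley–Wiener theorem,
$$\int\frac{|\log|G(k)||}{1+k^2}\,dk<\infty .$$
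This excludes Gaussian decay at either end.

The last edge of an active chain is free forward. Moving backward from it, we reach an edge $e$ that is free forward and that either starts at a time $\le0$ or has no predecessor that is free forward. In the first case we are done. Consider the second, and put $t_1=t_e^-$.

We claim that $\Sigma(\psi_e)$ contains no $z$ such that $\ell_t(z)=0$ for some $t\le t_1$. Otherwise, $\ell_t(z)$ has a constant sign $\sigma$ for $t>t_1$, and by (a) the edge $e$ is $\sigma$-free forward. Its $\sigma$-predecessor must then be inactive, so $\Pi_{t_1}^\sigma\psi_e=0$. By (b) and (a), the edge $e$ is also $(-\sigma)$-free forward. Its other predecessor is therefore inactive too, and $\psi_e=0$. This contradiction proves the claim.

Now follow the iterated $+$ predecessors of $e$. They are active as long as their amplitude equals $\psi_e$. Suppose that $e'$ is the first one with $\psi_{e'}\ne\psi_e$, and let $t\le t_1$ be its final time. Then $\Pi_t^+(\psi_{e'}-\psi_e)=0$. By (b) and the claim, $\Sigma(\psi_{e'})$ contains both unit vectors of $\{\ell_t=0\}$. One of them satisfies $\ell_s>0$ for all $s<t$. By (a), the edge $e'$ and all its iterated $+$ predecessors are active. Thus $e$ is free backward.

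*Case 2: all $\psi_e$ belong to $\widehat H_\infty$.* For $a\in C(\mathbb S^1)$, consider the anti-Wick operator
$$\mathsf T_a=\frac1{2\pi}\int a(z/|z|)\langle\cdot,\phi_z\rangle\phi_z\,dz .$$
We have $\mathsf T_1=1$, and $\mathsf T_a\mathsf T_{a'}-\mathsf T_{aa'}$ is compact by the global calculus of [S, Chapter IV]. So these operators define a projection-valued measure $\mathsf E$ on $\mathbb S^1$, acting on $\widehat H_\infty$.

If $a$ is supported in $\{\pm\ell_t>0\}$, then $\Pi_t^\mp\mathsf T_a$ is of trace class by (2.19). Therefore
$$\mathsf E(\{\pm\ell_t>0\})\le\Pi_t^\pm. \tag{2.20}$$

Let $\mathcal T$ be the finite set of junction times of the chains through $e_0$. Suppose first that $\mathsf E(\Gamma)\psi_{e_0}\ne0$ for an arc $\Gamma$ on which no $\ell_t$, $t\in\mathcal T$, vanishes. Consider the chain through $e_0$ whose sign at each junction is that of $\ell_t$ on $\Gamma$. Along it, $\mathsf E(\Gamma)\psi_e$ is constant by (2.18) and (2.20). Its signs change at most once, because $\ell_t$ is affine in $t$.

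Otherwise, $\mathsf E(\{\ell_{t_*}=0\})\psi_{e_0}\ne0$ for some $t_*\in\mathcal T$. By (2.20), this projection commutes with all the $\Pi_t^\pm$, and we restrict to its range. There $1=R^++R^-$, where $R^\pm$ are the projections associated with the two points of $\{\ell_{t_*}=0\}$. We label them so that
$$\Pi_t^\pm=R^\pm\quad(t>t_*),\qquad\Pi_t^\pm=R^\mp\quad(t<t_*).$$
An edge that ends after $t_*$ is $\sigma$-free forward if $R^\sigma\psi_e\ne0$. An edge that starts before $t_*$ is $\sigma$-free backward if $R^{-\sigma}\psi_e\ne0$.

Suppose that no edge is free in both directions. Then no active edge contains $t_*$ in its time interval. So there are active edges $e$ and $e'=e^\sigma$ that meet at time $t_*$. As $e$ is free backward, $e'$ is not $\sigma$-free forward. As $e'$ is free forward, $e$ is not $\sigma$-free backward. Hence
$$R^\sigma\psi_{e'}=0,\qquad R^{-\sigma}\psi_e=0. \tag{2.21}$$
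This holds for every such pair of active edges. It follows that the $(-\sigma)$-successor of $e$ and the $(-\sigma)$-predecessor of $e'$ are inactive. By (2.18),
$$\psi_e=\Pi_{t_*}^\sigma\psi_e=\Pi_{t_*}^\sigma\psi_{e'}=\psi_{e'}.$$
With (2.21), this gives $\psi_e=0$, a contradiction. ∎

A chain given by Lemma 2.5 is a limit ray, so one of its edges is seen. But seen edges are inactive. We conclude that
$$\psi_e=0\quad\text{for every edge whose time interval meets }(0,T). \tag{2.22}$$

#### Step 4. Waves that focus on a vertex

Fix a vertex and $t_0\in(0,T)$, and let $f^\pm$ be given by Lemma 2.4. We show that $f^\pm=0$.

By (2.22), their spectral measures on $Y$ have no atoms. Let $F^\pm$ be the supports of these measures, with the countably many directions of geodesics that join this vertex to a vertex removed. Then $f^\pm=\mathbf 1_{F^\pm}f^\pm$.

By (2.14), the edges that arrive at time $t_0$ along $F^-$ are not seen, and neither are those that leave at time $t_0$ along $F^+$. These edges have no other endpoint. Two of them cannot form a chain, since that chain would be a limit ray. Thus
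$$(F^-+\pi)\cap F^+=(F^--\pi)\cap F^+=\emptyset. \tag{2.23}$$

Suppose that $f^-\notin\widehat H_\infty$, where now $H=L^2(Y;\mathcal K)$. By (D), there is a nonzero $f\in L^2(Y)$ that vanishes almost everywhere off $F^-$, such that $k=e^{-i\pi|D_y|}f$ vanishes almost everywhere off $F^+$. By (2.23),
$$k\cdot\tau_{\pi}f=k\cdot\tau_{-\pi}f=0\quad\text{almost everywhere.}$$
Since $\cos(\pi|D_y|)=\frac12(\tau_\pi+\tau_{-\pi})$, we get
$$\|\cos(\pi|D_y|)f\|^2=\operatorname{Re}\langle k,\cos(\pi|D_y|)f\rangle=0 .$$
So all the frequencies of $f$ lie in $\frac12+\mathbb Z$. With $f_\pm=\Pi^\pm f$, it follows that $k=\tau_\pi(f_+-f_-)$. Then
$$0=k\cdot\tau_\pi f=\tau_\pi(f_+^2-f_-^2).$$
The integrable function $f_+^2$ has only positive frequencies, and $f_-^2$ has only negative ones. Both must vanish, so $f=0$, a contradiction.

Hence $f^-\in\widehat H_\infty$, where $\Pi^\pm$ commute with Borel functions of $y$. By (2.16), the vector $f^+$ is carried by $(F^-+\pi)\cup(F^--\pi)$. It is also carried by $F^+$. By (2.23), $f^+=0$, and so $f^-=0$.

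We can now conclude. Let $t\in(0,T)$. By Lemma 2.4, $u(t)$ has no mass at the vertices, and all the vectors $u^\pm$ with $t_0\in(0,T)$ vanish. By Egorov's theorem, $\mu_t$ gives no mass to the edges that have an endpoint at a time in $(0,T)$. Every other edge is a limit ray, hence is seen, and does not meet $\operatorname{supp}\mu_t$ at time $t$. Thus $\|u(t)\|\to0$, which is absurd. Theorem 1.5 is proven. ∎

## 3. An example and an open question

### 3.1. An unobserved diagonal

Let $\Omega$ be a polygon, and let $\Delta$ be a segment that joins two vertices through the interior of $\Omega$. At each endpoint, let $\alpha\ne\pi$ be the interior angle, and let $\theta$ be the angle between $\Delta$ and one of the sides. Assume that none of $\pi$, $2\theta+\pi$, $2\theta-\pi$ belongs to $2\alpha\mathbb Z$. Take $b(x)=\operatorname{dist}(x,\Delta)$.

All fields in $\mathfrak X$ vanish at the endpoints of $\Delta$. Therefore the curve that runs back and forth along $\Delta$ is a ray, and $\{b>0\}$ fails the $t$-GCC for every $T$.

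On the other hand, a limit ray that arrives along $y=\theta$ leaves along $y=\theta\pm\pi$. By our assumption, it does not return along $\Delta$. So a limit ray can stay in $\Delta$ for a time equal to its length $|\Delta|$, and no longer. Theorem 1.5 shows that (1.3) holds exactly when $T>|\Delta|$.

### 3.2. An open question

The example shows that the condition of Theorem 1.4 is not necessary in general. We have found the exact condition only for flat polygons. Is the analogue of (1.4) sufficient in polyhedra of dimension at least three, or in polygons with curved analytic sides? Our proof does not settle these cases. Step 4 of Section 2.4 uses the fact that only countably many geodesics join two singular points, and this can fail in both settings.
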